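\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\defeq}{\overset{\mathrm{def}}{=}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\ab}{\mathrm{ab}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
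\theoremstyle{remark}
\newtheorem{rem}{Remark}[thm]

\begin{document}

\title[Outer automorphism groups of free profinite groups]{Rigidity of outer automorphism groups of free profinite groups: with a profinite Dyer-Formanek theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The automorphism group and the outer automorphism group of a discrete free group of finite rank $\ge 3$ have only inner automorphisms, and even coincide with their abstract commensurators. In the present paper, we settle the corresponding problem for free profinite groups. If $F$, $F'$ are free profinite groups of finite rank $\ge 2$, then we show that every continuous open homomorphism from an open subgroup of $\Out(F)$ to $\Out(F')$ is induced by a unique outer isomorphism $F\overset{\sim}{\to}F'$. In particular, $\Out(F)$ is complete and is its own abstract commensurator. This includes rank $2$, where the discrete statement is false, and holds equally for free prosolvable groups. The proof classifies the quotients of the form $\PGL_d(\Fp)$, for large $p$, of open subgroups of $\Aut(F)$, and recovers the finite quotients of $F$ inside them. We also prove that $\Aut(F)$ is complete and is its own abstract commensurator whenever $F$ is a nonabelian free pro-$\cC$ group of finite rank for a full-formation $\cC$, e.g., a free pro-$p$ group.
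\end{abstract}

\maketitle

\renewcommand{\labelenumi}{(\roman{enumi})}

\tableofcontents

\section*{Introduction}

All homomorphisms between profinite groups considered below are continuous, and such a homomorphism is called \textit{open} if its image is open. We shall call a discrete (respectively, profinite) group $G$
\begin{itemize}
\item \textit{complete} if $G$ is center-free, and all of its automorphisms are inner;
\item \textit{commensurator rigid} if every isomorphism between subgroups of finite index (respectively, open subgroups) of $G$ is conjugation by a unique element of $G$.
\end{itemize}
The second property implies the first, and says that $G$ is its own abstract commensurator. Write $F_n$ for the discrete free group of finite rank $n$. Baumslag conjectured that the automorphism tower of $F_n$ is very short. This was confirmed by Dyer-Formanek, whose result was strengthened much later by Bridson-Wade [cf.\ \cite{DF}, \cite{BW}]:
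\begin{thm}[Dyer-Formanek; Bridson-Wade]\label{DFthm}
The group $\Aut(F_n)$ is complete if $n\ge 2$, and commensurator rigid if $n\ge 3$.
\end{thm}
For outer automorphism groups, completeness is due to Khramtsov and to Bridson-Vogtmann [cf.\ \cite{K}, \cite{BV}]. Commensurator rigidity is due to Farb-Handel for $n\ge 4$ and to Horbez-Wade for $n=3$ [cf.\ \cite{FH}, \cite{HW}]:
\begin{thm}[Khramtsov; Bridson-Vogtmann; Farb-Handel; Horbez-Wade]\label{FHthm}
The group $\Out(F_n)$ is commensurator rigid, hence complete, if $n\ge 3$.
\end{thm}
Both conclusions fail for $\Out(F_2)\cong\GL_2(\mathbb{Z})$. In countably infinite rank, completeness has been proved by Tolstykh [cf.\ \cite{T}].

Now let $F$ be a free profinite group of finite rank $\ge 2$. Then $\Aut(F)$ and $\Out(F)$ are profinite groups, and the latter is the target of the outer Galois representation of an affine hyperbolic curve in characteristic $0$. The problem that we treat is whether Theorems \ref{DFthm}, \ref{FHthm} hold for these groups. The basic example of a commensurator rigid profinite group is the absolute Galois group of $\mathbb{Q}$, by the Neukirch-Uchida theorem [cf.\ \cite{U}; see \cite{BEW}, \cite{Bet} for commensurators of profinite groups]. On the other hand, passage to profinite groups can create many automorphisms, as happens for braid groups [cf.\ \cite{MN}]. Moreover, the determinant shows that the closure of $\Out(F_n)$ has infinite index in $\Out(F)$, so the discrete theorems do not apply. As far as we know, not even the completeness of $\Aut(F)$ has been established before, either in the profinite or in the pro-$p$ case.

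Let $\cC$ be a nontrivial full-formation; $F$, $F'$ free pro-$\cC$ groups of finite rank $\ge 2$. Our first result is the counterpart of Theorem \ref{DFthm} [cf.\ Theorem \ref{autthm}]:
\begin{introthm}\label{thmA}
Every isomorphism from an open subgroup of $\Aut(F)$ onto an open subgroup of $\Aut(F')$ is of the form $g\mapsto\alpha g\alpha^{-1}$ for a unique isomorphism $\alpha:F\overset{\sim}{\to}F'$.
\end{introthm}
As in \cite{DF}, the first step is to recognize the subgroup of inner automorphisms. No such subgroup is available in $\Out(F)$, and we work with linear quotients instead. For a normal open subgroup $N\subseteq F$, write $A(N)$ for the group of automorphisms of $F$ that induce the identity on $F/N$. Each $\Fp[F/N]$-module $V$ determines a homomorphism
\begin{equation*}
\rho_V:A(N)\to\PGL(H^1(F,V)).
\end{equation*}
These are mod $p$ versions of the representations studied by Grunewald-Lubotzky [cf.\ \cite{GL}]. We prove that, for large $p$, there are no other quotients of this shape [cf.\ Theorem \ref{classify}]:
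\begin{introthm}\label{thmB}
Let $S\subseteq\Aut(F)$ be an open subgroup; $d\ge 2$ an integer. Then there exists a characteristic open subgroup $N\subseteq F$ with $A(N)\subseteq S$ such that, for all sufficiently large prime numbers $p$, every surjection $S\twoheadrightarrow\PGL_d(\Fp)$ has the same kernel on $A(N)$ as $\rho_V$ for some absolutely simple $\Fp[F/N]$-module $V$.
\end{introthm}
Let us call $\cC$ \textit{large} if it contains $\mathbb{Z}/p\mathbb{Z}$ for all but finitely many $p$. Examples are the classes of all finite groups, of all finite solvable groups, and of all finite groups of order prime to a given integer. Our main result is the following [cf.\ Corollary \ref{maincor}]:
\begin{introthm}\label{thmC}
Suppose that $\cC$ is large. Then every open homomorphism from an open subgroup of $\Out(F)$ to $\Out(F')$ is induced by a unique outer isomorphism $F\overset{\sim}{\to}F'$. Likewise, every open homomorphism from an open subgroup of $\Aut(F)$ to $\Aut(F')$ is induced by a unique isomorphism $F\overset{\sim}{\to}F'$.
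\end{introthm}
Note that neither injectivity nor equality of the ranks is assumed in Theorem \ref{thmC}. Taking $F=F'$, we obtain the answer to our problem:
\begin{introcor}\label{corD}
Let $F$ be a free profinite or free prosolvable group of finite rank $\ge 2$. Then $\Aut(F)$ and $\Out(F)$ are commensurator rigid, hence complete. The same holds for $\Aut(F)$ if $F$ is a free pro-$p$ group of finite rank $\ge 2$.
\end{introcor}
Let us describe the idea of the proof of Theorem \ref{thmC}. Theorem \ref{thmB} lets us transport irreducible characters, together with their stabilizers, from $F'$ to $F$. Given a finite quotient $\Gamma'=F'/K'$, we induce to $F'$ a character of $K'$ of order $p$ that generates a copy of $\Fp[\Gamma']$. For each simple $\Fp[\Gamma']$-module $V'$, the stabilizer in $A(K')$ of the induced character acts on a distinguished subspace of $H^1(F',V')$ just as $\Gamma'$ acts on $V'$. Thus, $\Gamma'$ itself becomes visible in the linear quotients, and a comparison of degrees shows that it is a quotient of a subgroup of fixed index of $F$.

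The use of a layer isomorphic to a group ring goes back to Uchida and Jarden-Ritter [cf.\ \cite{U}, \cite{JR}]. Characters induced from such a layer were used by de Smit to characterize number fields [cf.\ \cite{Cet}; see also \cite{So}]. Our treatment of chief factors follows the theory of crowns, as in \cite{DL}. In order to show that the maps we encounter are inner, we apply a theorem of Jarden/Jarden-Ritter and a theorem of Minamide-Sawada-Tsujimura [cf.\ Theorem \ref{inner}]. Theorems \ref{thmB}, \ref{thmC} depend on the classification of finite simple groups [cf.\ Theorem \ref{finite}], while Theorem \ref{thmA} does not. Our method does not decide whether $\Out(F)$ is complete for a free pro-$p$ group $F$ [cf.\ Remark \ref{lastrem}].

The sections are arranged in the following way. In \S 1, we collect the facts on free pro-$\cC$ groups that we need. In \S 2, we establish Theorem \ref{thmA}. In \S 3, we study projective linear quotients and establish Theorem \ref{thmB}. In \S 4, we deduce Theorem \ref{thmC}.

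\section*{Notations and conventions}

\textbf{Numbers:} The letters $p$, $l$ always stand for prime numbers. We shall write $\Fp$ for the field with $p$ elements; $\Qp$ for the field of $p$-adic numbers; $\mu_p\subseteq\mathbb{C}^{\times}$ for the subgroup of order $p$.

\textbf{Groups:} A \textit{full-formation} is a class $\cC$ of finite groups closed under subgroups, quotients, and extensions. We shall write $\Sigma(\cC)$ for the set of $p$ such that $\mathbb{Z}/p\mathbb{Z}\in\cC$. Let $G$ be a profinite group. We shall write $[G,G]$ for its closed commutator subgroup; $G^{\ab}\defeq G/[G,G]$. Tensor products of $G^{\ab}$ with a field are taken over $\widehat{\mathbb{Z}}$. We shall call $G$ \textit{slim} if every open subgroup has trivial centralizer in $G$. An endomorphism of a slim group that is the identity on an open subgroup is the identity.

\textbf{Representations:} Let $G$ be a profinite group. We shall write $\Irr(G)$ for the set of irreducible complex characters of finite quotients of $G$. A character is \textit{nonlinear} if its degree is $\ge 2$. All $\Fp[G]$-modules are finite and discrete. For $\tau\in\Irr(G)$ (respectively, for a module $V$), we shall write $Z(\tau)$ (respectively, $Z(V)$) for the subgroup of elements that act as scalars. An automorphism $g$ of $G$ acts on characters, isomorphism classes of modules, and cocycles by composition with $g^{-1}$.

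Let $\Gamma$ be a finite group of order prime to $p$. Fix an embedding $\overline{\mathbb{F}}_p^{\times}\hookrightarrow\mathbb{C}^{\times}$. Then the Brauer character maps the set of isomorphism classes of absolutely simple $\Fp[\Gamma]$-modules injectively into $\Irr(\Gamma)$, compatibly with automorphisms, induction, degrees, kernels, and $Z(-)$. If $p\equiv 1\pmod{|\Gamma|}$, then all simple modules are absolutely simple, and this map is bijective.

For a subspace $W$ of a finite dimensional vector space $H$, we shall write $\GL(H;W)\subseteq\GL(H)$ for the pointwise stabilizer of $W$. This group is transitive on $H\setminus W$ and surjects onto $\GL(H/W)$.

\section{Automorphisms of free pro-$\cC$ groups}

In the present section, we recall known results and draw some consequences of Gasch\"utz's lifting lemma.

From now on, let $\cC$ be a nontrivial full-formation; $F$ a free pro-$\cC$ group of finite rank $n\ge 2$. Write $A\defeq\Aut(F)$. The subgroups $A(N)$, for $N\subseteq F$ characteristic and open, are normal in $A$ and form a basis of neighborhoods of $1$. We identify $F$ with the group of its inner automorphisms. We use the notations $n'$, $A'$, $A'(-)$ for a second such group $F'$.

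\begin{prop}\label{basic}
Let $p\in\Sigma(\cC)$. Then the following hold:
\begin{enumerate}
\item An open subgroup of $F$ of index $m$ is free pro-$\cC$ of rank $1+m(n-1)$. The group $F$ is slim, and its surjective endomorphisms are bijective.
\item Let $N\subseteq F$ be a normal open subgroup; $\Gamma\defeq F/N$. Then $N^{\ab}\otimes\Qp\cong\Qp[\Gamma]^{n-1}\oplus\Qp$. If $p\nmid|\Gamma|$, then the same holds with $\Fp$ in place of $\Qp$.
\item For an $\Fp[F]$-module $V$, it holds that $\dim H^1(F,V)=(n-1)\dim V+\dim V^F$.
\end{enumerate}
\end{prop}

\begin{proof}
For assertion (i), see \cite{RZ}, Theorem 3.6.2, \S 8.7, and Proposition 2.5.2. Assertion (ii) is Gasch\"utz's theorem [cf.\ \cite{G}]. Assertion (iii) holds because a cocycle may be prescribed arbitrarily on a basis of $F$.
\end{proof}

\begin{thm}\label{inner}
\mbox{}
\begin{enumerate}
\item {\rm (cf.\ \cite{J}; \cite{JR}, Theorem B)} An automorphism of $F$ that preserves each normal open subgroup is inner.
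\item {\rm (cf.\ \cite{MST}, Theorem C)} Let $\beta:U\overset{\sim}{\to}U_1$ be an isomorphism between open subgroups of $F$. Suppose that $\beta(I)$ is conjugate to $I$ in $F$ for each pro-cyclic subgroup $I\subseteq U$. Then $\beta$ is conjugation by an element of $F$.
\end{enumerate}
\end{thm}

\begin{lem}[Gasch\"utz]\label{lift}
Let $\pi_1,\pi_2:F\twoheadrightarrow G$ be surjections onto a profinite group. Then $\pi_2=\pi_1\circ g$ for some $g\in A$. In particular, every automorphism of a quotient of $F$ lifts to $F$.
\end{lem}

\begin{proof}
By \cite{RZ}, Proposition 2.5.4, the image via $\pi_2$ of a basis of $F$ lifts along $\pi_1$ to a generating $n$-tuple of $F$. This defines a surjective, hence bijective, endomorphism $g$.
\end{proof}

\begin{lem}\label{image}
Let $N\subseteq F$ be a normal open subgroup; $\Gamma\defeq F/N$; $p\in\Sigma(\cC)$. Then the following hold:
\begin{enumerate}
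\item Let $V_1,\ldots,V_r$ be pairwise nonisomorphic simple $\Fp[\Gamma]$-modules. Regard $H^1(F,V_j)$ as a vector space over the field $\End_{\Gamma}(V_j)$. Then the image of $A(N)$ in $\prod_j\GL(H^1(F,V_j))$ is $\prod_j\GL(H^1(F,V_j);H^1(\Gamma,V_j))$.
\item Suppose that $p\nmid|\Gamma|$. Let $V$ run over the isomorphism classes of absolutely simple $\Fp[\Gamma]$-modules such that $\dim H^1(F,V)\ge 2$. Then the homomorphisms $\rho_V:A(N)\to\PGL(H^1(F,V))$ are surjective and have pairwise distinct kernels.
\item Every automorphism of $N^{\ab}$ that lies in $1+|\Gamma|\End_{\Gamma}(N^{\ab})$ is induced by an element of $A(N)$. In particular, $A(N)$ has open image in $\End_{\Gamma}(N^{\ab}\otimes\Qp)^{\times}$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with assertion (i). The image is clearly contained in the stated product. Let $(h_j)_j$ be an element of this product. Choose cocycles $c_{j,1},\ldots,c_{j,\delta_j}$ whose classes form a basis of $H^1(F,V_j)/H^1(\Gamma,V_j)$, and cocycles $c'_{j,i}$ that represent $h_j([c_{j,i}])$. Restriction embeds $H^1(F,V_j)/H^1(\Gamma,V_j)$ into $\Hom_{\Gamma}(N^{\ab},V_j)$. Hence each of the families $(c_{j,i})$, $(c'_{j,i})$ maps $N$ onto the semisimple module $P\defeq\bigoplus_jV_j^{\delta_j}$, and so defines a surjection $F\twoheadrightarrow P\rtimes\Gamma$ over $\Gamma$. By Lemma \ref{lift}, these surjections differ by an automorphism, which necessarily lies in $A(N)$. This proves assertion (i). Assertion (ii) follows, since $H^1(\Gamma,V)=0$ in this case.

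We turn to assertion (iii). Since $|\Gamma|$ annihilates $H^2(\Gamma,N^{\ab})$, an automorphism as in the statement fixes the class of the extension $F/[N,N]$. It therefore extends to an automorphism of $F/[N,N]$ over $\Gamma$, and we apply Lemma \ref{lift}.
\end{proof}

\begin{lem}\label{scalars}
Let $g\in A$ be such that $g(Z(\tau))=Z(\tau)$ for all nonlinear $\tau\in\Irr(F)$. Then $g$ is inner.
\end{lem}

\begin{proof}
By Theorem \ref{inner}, (i), it is enough to see that $g$ preserves each normal open subgroup $N\neq F$. Take $p\in\Sigma(\cC)$. Write $M$ for the kernel of $N\to N^{\ab}\otimes\Qp$; $M^+/M$ for the center of $F/M$. Then $M^+$ is the intersection of the $Z(\tau)$ for the nonlinear $\tau\in\Irr(F/M)$, so $g(M^+)=M^+$. By Proposition \ref{basic}, (ii), $M^+/M$ is the module of $F$-invariants of $N/M$, and $F/N$ acts faithfully on $(N/M^+)\otimes\Qp$. Thus, $N/M^+$ is the set of elements of $F/M^+$ with open centralizer, and $g(N)=N$.
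\end{proof}

\section{Isomorphisms between open subgroups of automorphism groups}

The aim of the present section is Theorem \ref{thmA}. We start by determining the homomorphisms that commute with an open subgroup of $A$ up to conjugation.

\begin{prop}\label{centralizer}
Let $U\subseteq F$ be an open subgroup; $\beta:U\to F$ an open homomorphism; $S\subseteq A$ an open subgroup that preserves $U$; $a:S\to F$ a continuous map such that $a(1)=1$. Suppose that
\begin{equation*}
\beta(g(x))=a(g)\,g(\beta(x))\,a(g)^{-1}\qquad(g\in S,\ x\in U).
\end{equation*}
Then $\beta$ is conjugation by a unique element of $F$.
\end{prop}

\begin{proof}
Uniqueness follows from slimness. The main point of the existence is the following:
\begin{quotation}
Claim \ref*{centralizer}.A: Let $H\subseteq\beta(U)$ be an open subgroup; $H_1\defeq\beta^{-1}(H)$. Then $\langle\Ind_H^F1,\tau\rangle\le\langle\Ind_{H_1}^F1,\tau\rangle$ for all $\tau\in\Irr(F)$.
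\end{quotation}

Indeed, take $p\in\Sigma(\cC)$, and regard characters as taking values in $\overline{\mathbb{Q}}_p$. Take a normal open subgroup $N$ of $F$ contained in $H\cap H_1$, and an open subgroup $S_1\subseteq S\cap A(N)$ such that $a(S_1)\subseteq N$. For $\tau\in\Irr(F/N)$, write $Y_\tau$ for the multiplicity space of $\tau$ in $N^{\ab}\otimes\overline{\mathbb{Q}}_p$. It is nonzero by Proposition \ref{basic}, (ii). By Lemma \ref{image}, (iii), the image of $S_1$ spans $\End_{F/N}(N^{\ab}\otimes\Qp)$, so the $Y_\tau$ are pairwise nonisomorphic simple $S_1$-modules. Now $H^{\ab}\otimes\overline{\mathbb{Q}}_p$ is the space of $H$-coinvariants of $N^{\ab}\otimes\overline{\mathbb{Q}}_p$. It is therefore the direct sum of the $Y_\tau$ with multiplicities $\langle\Ind_H^F1,\tau\rangle$, and similarly for $H_1$. Since $a(S_1)\subseteq H$, the surjection $H_1^{\ab}\twoheadrightarrow H^{\ab}$ induced by $\beta$ is $S_1$-equivariant. Claim \ref*{centralizer}.A follows.

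If $H$ is normal in $F$, then the claim shows that each $\tau\in\Irr(F/H)$ is trivial on $H_1$, so $\ker\beta\subseteq H_1\subseteq H$. Letting $H$ shrink, we see that $\beta$ is injective. A comparison of ranks gives $[F:U]=[F:\beta(U)]$, hence $[F:H_1]=[F:H]$ for every $H$. Thus, the claim yields $\Ind_H^F1=\Ind_{H_1}^F1$. In particular, an element of $F$ has a conjugate in $H$ if and only if it has a conjugate in $H_1$.

Let $I\subseteq U$ be pro-cyclic, and let $H$ run over the open subgroups of $\beta(U)$ that contain $\beta(I)$. By compactness, each of $I$, $\beta(I)$ is conjugate to a subgroup of the other. Since no closed subgroup of a profinite group is conjugate to a proper subgroup of itself, $I$ and $\beta(I)$ are conjugate. We conclude by Theorem \ref{inner}, (ii).
\end{proof}

\begin{lem}\label{nolie}
Let $U\subseteq F$ be an open subgroup; $R\subseteq U$ a normal closed subgroup of $U$ that is preserved by an open subgroup of $A$. Then $U/R$ is not a $p$-adic Lie group with nonzero semisimple Lie algebra.
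\end{lem}

\begin{proof}
Suppose that it is. After shrinking $U$ [and intersecting $R$ with it], we may assume that $U$ is characteristic. Write $K$ for the intersection of the finitely many $g(R)$, $g\in A$; $L\defeq F/K$. Then $L$ is a compact $p$-adic Lie group. Its Lie algebra $\mathfrak{l}$ is a subdirect product of nonzero semisimple Lie algebras, hence nonzero and semisimple. Let $L_0\subseteq L$ be a characteristic open uniform subgroup [cf.\ \cite{DDMS}].

The group $\Out(L)$ is finite. To see this, note that $\Aut(L)$ preserves the lattice $\log L_0\subseteq\mathfrak{l}$, while the image of $L$ in $\Aut(\mathfrak{l})$ is open. Hence the image of $L$ has finite index in that of $\Aut(L)$. An automorphism $\sigma$ that acts trivially on $\mathfrak{l}$ is trivial on $L_0$, so $x^{-1}\sigma(x)$ lies in the [finite] centralizer of $L_0$ for all $x\in L$. There are only finitely many such $\sigma$.

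Since $K$ is characteristic, Lemma \ref{lift} implies that $\Aut(L)$ is transitive on the generating $n$-tuples of $L$. Thus, these tuples form finitely many orbits under simultaneous conjugation by $L$. In a finite quotient $\overline{L}$, the image of an orbit has at most $|\overline{L}|$ elements; as $n\ge 2$ and $L$ is infinite, each orbit has Haar measure $0$ in $L^n$. On the other hand, the generating tuples form a nonempty open set, because the Frattini subgroup of $L$ is open. This is a contradiction.
\end{proof}

\begin{thm}\label{autthm}
Let $S\subseteq A$, $S'\subseteq A'$ be open subgroups; $\Phi:S\overset{\sim}{\to}S'$ an isomorphism. Then there exists a unique isomorphism $\alpha:F\overset{\sim}{\to}F'$ such that $\Phi(g)=\alpha g\alpha^{-1}$ for all $g\in S$.
\end{thm}

\begin{proof}
Write $U\defeq S\cap F$; $U'\defeq S'\cap F'$. We begin with the following:
\begin{quotation}
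Claim \ref*{autthm}.A: It holds that $\Phi(U)=U'$.
\end{quotation}

Indeed, by symmetry, it is enough to derive a contradiction from the existence of a non-inner $\sigma\in\Phi(U)$. By Lemma \ref{scalars}, $\sigma$ moves $Z(\tau)$ for some nonlinear $\tau\in\Irr(F')$. Take $p\in\Sigma(\cC)$ and a characteristic open subgroup $N'\subseteq\ker\tau$ of $F'$. Write $\Lambda\defeq N'^{\ab}\otimes\Qp$. By Lemma \ref{image}, (iii), the image of $S'$ in $\GL(\Lambda)$ has the reductive Lie algebra $\mathfrak{g}\defeq\End_{F'/N'}(\Lambda)$. The Lie algebra $\mathfrak{u}$ of the image of the normal subgroup $\Phi(U)$ is an ideal of $\mathfrak{g}$, and $\sigma$ acts trivially on $\mathfrak{g}/\mathfrak{u}$.

The algebra $\mathfrak{g}$ is a product of factors indexed by the isotypic components of $\Lambda$, and $\sigma$ permutes these factors. Since Galois conjugate characters have the same $Z(-)$, the factor that belongs to $\tau$ is moved. This factor is noncommutative, since $\tau$ has multiplicity $(n'-1)\tau(1)\ge 2$ in $\Lambda$. For a noncentral element $x$ of it, $\sigma x\sigma^{-1}-x\in\mathfrak{u}$ is noncentral in $\mathfrak{g}$. Thus, the image of $U$ under the adjoint representation $S\overset{\sim}{\to}S'\to\GL(\mathfrak{g})$ has a nonzero semisimple Lie algebra. The kernel of this representation on $U$ is preserved by $S$, in contradiction to Lemma \ref{nolie}. Claim \ref*{autthm}.A follows.

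Write $\beta:U\overset{\sim}{\to}U'$ for the restriction of $\Phi$. Then
\begin{equation}\label{equiv}
\beta(g(x))=\Phi(g)(\beta(x))\qquad(g\in S,\ x\in U).
\end{equation}
Take a characteristic open subgroup $U_0'\subseteq U'$ of $F'$. Then $U_0\defeq\beta^{-1}(U_0')$ is preserved by $S$. For $y\in F'$, consider the automorphism $h_y:x\mapsto\beta^{-1}(y\beta(x)y^{-1})$ of $U_0$. If $\Phi(g)\in A'(U_0')$, then \eqref{equiv} gives
\begin{equation*}
h_y(g(x))=a(g)\,g(h_y(x))\,a(g)^{-1},\qquad a(g)\defeq\beta^{-1}\bigl(y\cdot\Phi(g)(y)^{-1}\bigr).
\end{equation*}
By Proposition \ref{centralizer}, $h_y$ is conjugation by a unique element $\alpha'(y)\in F$. The map $\alpha':F'\to F$ is a homomorphism that agrees with $\beta^{-1}$ on $U_0'$. By symmetry, there exists a homomorphism $\alpha:F\to F'$ that agrees with $\beta$ on an open subgroup. By slimness, $\alpha$ and $\alpha'$ are mutually inverse. By \eqref{equiv}, $\Phi(g)$ and $\alpha g\alpha^{-1}$ agree on an open subgroup of $F'$, hence coincide. Finally, any $\alpha$ as in the statement restricts to $\beta$ on $U$, and so is unique.
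\end{proof}

\section{Projective linear quotients in large characteristic}

In the present section, we locate a given quotient $\PGL_d(\Fp)$ in a layer of the filtration of $A$ by the subgroups $A(N)$, and thereby prove Theorem \ref{thmB}. We need the following results on finite groups.

\begin{thm}\label{finite}
\mbox{}
\begin{enumerate}
\item {\rm (cf.\ \cite{LM})} Let $L$ be a finite group that is generated by $n$ elements and has a unique minimal normal subgroup $W$, which is nonabelian. If $|W|$ exceeds a suitable constant, then at least half of the $|W|^n$ lifts of a generating $n$-tuple of $L/W$ generate $L$.
\item {\rm (cf.\ the tables in \cite{At})} For nonabelian finite simple groups $T$, the ratio $|\Out(T)|/|T|$ tends to $0$ as $|T|\to\infty$.
\item {\rm (cf.\ \cite{GH}, Theorem 1)} If $V$ is a faithful simple module of a finite group $L$ over a field, then $\dim H^1(L,V)\le\frac{1}{2}\dim V$.
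\item {\rm (cf.\ \cite{LP}, Theorem 0.2)} Every subgroup $L\subseteq\GL_r(\Fp)$ has normal subgroups $L_3\subseteq L_2\subseteq L_1$ such that $[L:L_1]$ is bounded in terms of $r$ alone; $L_1/L_2$ is a product of simple groups of Lie type in characteristic $p$; $L_2/L_3$ is abelian of order prime to $p$; $L_3$ is a $p$-group.
\item {\rm (cf.\ \cite{Ar}; \cite{D}, Chapter IV)} Let $p\ge 11$; $d\ge 2$. Then $\PSL_d(\Fp)$ is not an alternating group, and is isomorphic to $\PSL_{\delta}(k)$, for a finite field $k$, only if $(\delta,k)=(d,\Fp)$. Every automorphism of $\PGL_d(\Fp)$ is inner or is the composite of an inner automorphism with the inverse transpose.
\end{enumerate}
\end{thm}

\begin{lem}\label{orbit}
Let $m$ be a positive integer. Then only finitely many normal open subgroups $M\subseteq F$ satisfy the following conditions:
\begin{itemize}
\item $M$ is the centralizer in $F$ of a nonabelian chief factor of a finite quotient of $F$;
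\item the $A$-orbit of $M$ has at most $m$ elements.
\end{itemize}
\end{lem}

\begin{proof}
Write $W\cong T^k$ for the chief factor, where $T$ is simple; $L\defeq F/M$. Then $W\subseteq L\subseteq\Aut(W)$, and $W$ is the unique minimal normal subgroup of $L$. It is enough to bound $|W|$.

Write $Q$ for the group of automorphisms of $L$ that are trivial on $L/W$. Then $Q$ embeds in $\Aut(W)$, and $Q/W$ centralizes $L/W$ in $\Out(W)$. Since $L$ permutes the $k$ simple factors transitively, an element of $Q/W$ is determined by the image of the first factor, together with the induced outer isomorphism onto this image. Hence $|Q|\le k|W||\Out(T)|$.

If $|W|$ is large, then, by Theorem \ref{finite}, (i), at least $|W|^n/2$ surjections $F\twoheadrightarrow L$ lift $F\twoheadrightarrow L/W$. Two of them with the same kernel differ by an element of $Q$, and all the kernels lie in the orbit of $M$ [cf.\ Lemma \ref{lift}]. Thus, $m\ge|T|^k/(2k|\Out(T)|)$, which bounds $|W|$ by Theorem \ref{finite}, (ii).
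\end{proof}

\begin{lem}\label{jordan}
Let $d$ be a positive real number. Then the following hold:
\begin{enumerate}
\item For every sufficiently small normal open subgroup $N\subseteq F$, each $\tau\in\Irr(F)$ of degree $\le d$ restricts to a sum of linear characters of $N$.
\item An open subgroup $S\subseteq A$ fixes only finitely many $\tau\in\Irr(F)$ of degree $\le d$.
\end{enumerate}
\end{lem}

\begin{proof}
By Jordan's theorem, a finite complex linear group of degree $\le d$ has an abelian subgroup of bounded index. Since $F$ has only finitely many open subgroups of each index, assertion (i) follows.

For assertion (ii), take $N$ as in (i) such that $A(N)\subseteq S$, and write $m\defeq[F:N]$. Let $\tau$ be fixed by $S$; $u$ a constituent of $\tau|_N$; $t$ the order of $u$. By Lemma \ref{image}, (iii), $u^{\lambda}$ is a constituent of $\tau|_N$ for each $\lambda\in\widehat{\mathbb{Z}}^{\times}$ congruent to $1$ modulo $m$. Hence $|(\mathbb{Z}/t\mathbb{Z})^{\times}|\le dm$, and $t$ is bounded. Since the constituents of $\tau|_N$ are conjugate, $\tau$ factors through the finite group $F/[N,N]N^t$.
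\end{proof}

\begin{thm}\label{classify}
Let $S\subseteq A$ be an open subgroup; $d\ge 2$ an integer. Then there exists a characteristic open subgroup $N\subseteq F$ with $A(N)\subseteq S$ that has the following property. If $p$ is sufficiently large, and $\rho:S\twoheadrightarrow\PGL_d(\Fp)$ is a surjection, then there exists an absolutely simple $\Fp[F/N]$-module $V$ such that $\dim H^1(F,V)=d$, and that $\rho$ and $\rho_V$ have the same kernel on $A(N)$.
\end{thm}

\begin{proof}
By Lemma \ref{jordan}, (ii), we may choose $N$ such that $A(N)\subseteq S$, and that every $S$-invariant $\tau\in\Irr(F)$ of degree $\le 2d$ is trivial on $N$. Below, ``$p$ is large'' refers to bounds that depend only on $S$ and $d$. Write $T\defeq\PSL_d(\Fp)$. If $T\subseteq P\subseteq\PGL_d(\Fp)$, then each nontrivial normal subgroup of $P$ contains $T$. In particular, $P$ has no nontrivial solvable normal subgroup, and no two nontrivial normal subgroups of $P$ commute.

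Fix a chain $F=K_0\supsetneq K_1\supsetneq\cdots$ of characteristic open subgroups with trivial intersection that cannot be refined, and an index $i_0$ such that $A(K_{i_0})\subseteq S$. Since $p$ is large, $\rho(A(K_{i_0}))\neq 1$. Let $i\ge i_0$ be the largest index such that $\rho(A(K_i))\neq 1$. Write
\begin{equation*}
G\defeq F/K_{i+1};\qquad W\defeq K_i/K_{i+1};\qquad Q\defeq A(K_i)/A(K_{i+1}).
\end{equation*}
By Lemma \ref{lift}, $Q$ is the group of all automorphisms of $G$ that are trivial on $G/W$. Moreover, $\rho$ induces a homomorphism on $Q$ whose image contains $T$. Since the chain cannot be refined, $W$ is characteristically simple and is a direct product of minimal normal subgroups of $G$.

\begin{quotation}
Claim \ref*{classify}.A: The group $W$ is abelian.
\end{quotation}

Indeed, otherwise $W=\prod_jW_j$, where the $W_j$ are nonabelian minimal normal subgroups of $G$. Then $G$ is the fiber product over $G/W$ of the groups $G_j\defeq G/\prod_{k\neq j}W_k$. Write $Q_j\subseteq Q$ for the group of automorphisms that are trivial on $G/W_j$. It is the group of automorphisms of $G_j$ over $G/W$, and embeds in $\Aut(W_j)$ because $W_j$ is center-free. The permutation action of $Q$ on $\{W_j\}_j$ has kernel $\prod_jQ_j$. Its image is the product of the symmetric groups on the sets of indices $j$ with mutually isomorphic extensions $G_j\twoheadrightarrow G/W$.

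As $T$ is not alternating, $\rho$ is nontrivial on $\prod_jQ_j$. Hence $\rho(Q_j)\neq 1$ for exactly one $j$, and $T\subseteq\rho(Q_j)$. By this uniqueness, $S$ preserves $W_j$, hence also the centralizer of $W_j$ in $F$. Lemma \ref{orbit} now bounds $|W_j|$ in terms of $[A:S]$. Since $p$ divides $|\Aut(W_j)|$ and is large, this is impossible. Claim \ref*{classify}.A follows.

\begin{quotation}
Claim \ref*{classify}.B: There exists an $S$-invariant absolutely simple $\Fp[F/K_i]$-module $V$ such that $H\defeq H^1(F,V)/H^1(F/K_i,V)$ has dimension $d$, and that $\ker\rho\cap A(K_i)$ is the kernel of $A(K_i)\twoheadrightarrow\PGL(H)$.
\end{quotation}

Indeed, $W$ is a semisimple $G/W$-module over a prime field. Let $V_1,\ldots,V_r$ be its pairwise nonisomorphic simple constituents. Write $H_j\defeq H^1(G,V_j)/H^1(G/W,V_j)$, regarded as a vector space over $\End_G(V_j)$. We have $Q$-equivariant exact sequences
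\begin{equation*}
0\to H_j\to\Hom_G(W,V_j)\to H^2(G/W,V_j),
\end{equation*}
where $Q$ acts trivially on the last term. Hence the kernel of $Q\to\prod_j\GL(H_j)$ acts on $W$ through an abelian group. Since the automorphisms that are trivial on both $W$ and $G/W$ form an abelian group, this kernel is solvable, and so is killed by $\rho$.

By Lemma \ref{image}, (i), the $A(K_i)$-stable subspace $H_j\subseteq H^1(F,V_j)/H^1(F/K_i,V_j)$ is zero or the whole space, and $Q\to\prod_j\GL(H_j)$ is surjective. It follows that $\rho|_Q$ factors through a single $\GL(H_j)$, and induces an injection on $\PGL(H_j)$. By Theorem \ref{finite}, (v), $\End_G(V_j)=\Fp$ and $\dim H_j=d$. Finally, $S$ permutes the $V_k$ compatibly with its action by conjugation on the kernels of the maps $A(K_i)\to\PGL(H_k)$, and only the $j$-th of these kernels equals $\ker\rho\cap A(K_i)$. Thus, $V\defeq V_j$ is $S$-invariant. Claim \ref*{classify}.B follows.

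Write $C\supseteq K_i$ for the kernel of the action of $F$ on $V$; $L\defeq F/C$. The proper subspace $H^1(F/K_i,V)\subseteq H^1(F,V)$ contains $H^1(L,V)$, and is $A(C)$-stable because $K_i$ is characteristic. By Lemma \ref{image}, (i), it equals $H^1(L,V)$. Hence Proposition \ref{basic}, (iii), and Theorem \ref{finite}, (iii), give $\dim V\le 2d$.

\begin{quotation}
Claim \ref*{classify}.C: The order of $L$ is prime to $p$.
\end{quotation}

Indeed, $L$ has no nontrivial normal $p$-subgroup, since $V$ is faithful and simple. Suppose that $p$ divides $|L|$. Since $p$ is large, Theorem \ref{finite}, (iv), shows that $L$ has a nonabelian chief factor of order divisible by $p$. A chief series of $L$ has at most $\log_p|L|\le 4d^2$ such factors. By the Jordan-H\"older theorem, the set of their centralizers in $F$ does not depend on the series, and so is preserved by $S$. Thus, any such centralizer $M$ has an $A$-orbit with at most $4d^2[A:S]$ elements, and Lemma \ref{orbit} bounds $[F:M]$. Since $p$ divides $[F:M]$ and is large, this is impossible. Claim \ref*{classify}.C follows.

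Therefore $H=H^1(F,V)$, and the Brauer character of $V$ is an $S$-invariant element of $\Irr(F)$ of degree $\le 2d$. In particular, $N\subseteq C$. Both $\rho$ and $\rho_V$ are defined on $S\cap A(C)\supseteq A(N)$. They map the normal subgroup $A(K_i)$ onto their [center-free] targets with the same kernel $R$. Hence the kernel of either of them on $S\cap A(C)$ consists of those $g$ for which $[g,A(K_i)]\subseteq R$. Theorem \ref{classify} is thereby proved.
\end{proof}

\section{Open homomorphisms to outer automorphism groups}

In the present section, we reconstruct $F'$ from the quotients classified in \S 3, and prove Theorem \ref{thmC}.

Suppose from now on that $\cC$ is large. Let $S\subseteq A$ be an open subgroup; $\Phi:S\to\Out(F')$ an open homomorphism. We let $S$ act on characters and isomorphism classes of modules of $F'$ via $\Phi$. Write
\begin{equation*}
c\defeq\frac{n'-1}{n-1}\in\mathbb{Q}.
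\end{equation*}

\begin{defi}\label{admissible}
We shall call a proper characteristic open subgroup $K'\subseteq F'$ \textit{admissible} if $F'/K'$ is center-free. In this case, we shall write $O(K')\subseteq\Out(F')$ for the image of $A'(K')$. For $p\in\Sigma(\cC)$ such that $p\equiv 1\pmod{[F':K']}$, we shall write $\mathcal{V}(K',p)$ for the [nonempty] set of isomorphism classes of simple $\Fp[F'/K']$-modules of dimension $\ge 2$.
\end{defi}

\begin{rem}\label{admrem}
\mbox{}
\begin{enumerate}
\item Each proper characteristic open subgroup $N'\subseteq F'$ contains an admissible subgroup. Namely, choose $p\in\Sigma(\cC)$ prime to $[F':N']$, and take the inverse image in $N'$ of the $F'$-invariants of $N'^{\ab}\otimes\Fp$ [cf.\ Proposition \ref{basic}, (ii)].
\item If $K'$ is admissible, then $O(K')=A'(K')/K'$. Hence $O(K')$ acts on $K'^{\ab}$, as well as on $H^1(F',V')$ for each $\Fp[F'/K']$-module $V'$. We regard $\rho_{V'}$ as a homomorphism on $O(K')$.
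\end{enumerate}
\end{rem}

\begin{prop}\label{transfer}
Let $K'\subseteq F'$ be an admissible subgroup; $N\subseteq F$ a sufficiently small characteristic open subgroup. Then $A(N)\subseteq\Phi^{-1}(O(K'))$. Moreover, for each sufficiently large $p\equiv 1\pmod{[F':K']}$, there exists an injective $S$-equivariant map $V'\mapsto V$ from $\mathcal{V}(K',p)$ to the set of isomorphism classes of absolutely simple $\Fp[F/N]$-modules such that
\begin{itemize}
\item $\dim H^1(F,V)=\dim H^1(F',V')=(n'-1)\dim V'$;
\item $\rho_V$ and $\rho_{V'}\circ\Phi$ are surjective on $A(N)$ and have the same kernel there.
\end{itemize}
\end{prop}

\begin{proof}
Write $S_0\defeq\Phi^{-1}(O(K'))$. Let $N$ be contained in the subgroups given by Theorem \ref{classify} for $S_0$ and all $d\le(n'-1)[F':K']$. Since $\Phi$ is open, there exists a normal open subgroup $K_1'\subseteq K'$ of $F'$ such that $\Phi(A(N))$ contains the image of $A'(K_1')$. Suppose that $p$ is large; in particular, $p\nmid[F:N][F':K_1']$. By Lemma \ref{image}, (ii), applied to $K_1'$, the homomorphisms $\rho_{V'}\circ\Phi$ are surjective on $A(N)$ and have pairwise distinct kernels there. Theorem \ref{classify}, applied to $\rho_{V'}\circ\Phi$ on $S_0$, provides $V$. By Lemma \ref{image}, (ii), applied to $N$, the common kernel on $A(N)$ determines $V$, just as it determines $V'$. Hence $V'\mapsto V$ is well-defined and injective. Conjugating this kernel by elements of $S$, we obtain the equivariance.
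\end{proof}

The next lemma will be applied to both $F$ and $F'$.

\begin{lem}\label{subspace}
Let $N\subseteq F$ be a normal open subgroup; $u$ a linear character of $N$; $B\subseteq A(N)$ a subgroup such that the orbit $Bu$ is contained in the orbit $Fu$ under conjugation; $p\in\Sigma(\cC)$ prime to $[F:N]$; $V$ an $\Fp[F/N]$-module. Write $E\supseteq N$ for the stabilizer of $u$ in $F$; $M\defeq\bigcap_{\gamma\in F}\ker(\gamma u)$; $W\defeq H^1(F/M,V)\subseteq H^1(F,V)$. Then the following hold:
\begin{enumerate}
\item The formula $gu=\eta(g)^{-1}u$ defines a homomorphism $\eta:B\to N_F(E)/E$, where $N_F(E)$ is the normalizer of $E$.
\item The subspace $W$ is $B$-stable, and is isomorphic to a $B$-submodule of $V^E$, where $B$ acts on $V^E$ via $\eta$. In particular, $B$ acts on $W$ through a group of order prime to $p$.
\item If $u$ has order $p$ and generates a free $\Fp[F/N]$-submodule of $\Hom(N,\mu_p)$, then $E=N$, and $W\cong V$ as $B$-modules.
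\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) holds because the actions of $A(N)$ and $F$ on $N^{\ab}$ commute. Write $X\defeq\Hom(N/M,\mathbb{C}^{\times})$, in additive notation. This is the finite abelian group generated by $Fu$, and the group $\Delta\defeq(F/N)\times\eta(B)$, of order prime to $p$, acts on it. Restriction to $N$ gives a $B$-equivariant isomorphism $W\cong(X[p]\otimes V)^F$. The exact sequence
\begin{equation*}
0\to X[p]\to X\overset{p}{\to}X\to X/pX\to 0
\end{equation*}
shows that the semisimple $\Fp[\Delta]$-modules $X[p]$ and $X/pX$ are isomorphic. The latter is a quotient, hence a direct summand, of the permutation module $\Fp[Fu]$. Finally, $x\mapsto\sum_{\gamma\in F/E}\gamma u\otimes\gamma x$ is an isomorphism $V^E\overset{\sim}{\to}(\Fp[Fu]\otimes V)^F$, under which $g\in B$ acts as $\eta(g)$. This proves assertion (ii). In the situation of assertion (iii), $X[p]=X\cong\Fp[Fu]$, so $W$ is the whole of $V^E=V$.
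\end{proof}

\begin{prop}\label{reconstruct}
Let $K'\subseteq F'$ be an admissible subgroup; $\Gamma'\defeq F'/K'$. Then there exist an open subgroup $D\subseteq F$ of index $c$ [so $c$ is an integer] and a surjection $\pi:D\twoheadrightarrow\Gamma'$ that satisfy the following conditions for each nonlinear $\tau\in\Irr(\Gamma')$:
\begin{itemize}
\item[(a)] $\Ind_D^F(\tau\circ\pi)$ is irreducible;
\item[(b)] if $c=1$, then $g(\pi^{-1}(Z(\tau)))=\pi^{-1}(Z(\Phi(g)\tau))$ for all $g\in S$.
\end{itemize}
\end{prop}

\begin{proof}
Write $e\defeq|\Gamma'|$. Take $N$ small enough for Proposition \ref{transfer} and for Lemma \ref{jordan}, (i), with $d=ce$. Take a normal open subgroup $K_1'\subseteq K'$ of $F'$ such that $\Phi(A(N))$ contains the image of $A'(K_1')$. Fix $p\in\Sigma(\cC)$ that is congruent to $1$ modulo $[F:N][F':K_1']$ and large enough for Proposition \ref{transfer}.

By Proposition \ref{basic}, (ii), some $u'\in\Hom(K',\mu_p)$ generates a free $\Fp[\Gamma']$-module of rank one. The character $\theta'\defeq\Ind_{K'}^{F'}u'$ is irreducible of degree $e\ge 2$. Write
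\begin{equation*}
B\defeq\{g\in A(N)\,\vert\,\Phi(g)\theta'=\theta'\}=\{g\in A(N)\,\vert\,\Phi(g)u'\in F'u'\}.
\end{equation*}

\begin{quotation}
Claim \ref*{reconstruct}.A: There exists a linear character $u$ of $N$ such that $Bu\subseteq Fu$, and that, in the notation of Lemma \ref{subspace}, $[F:E]\le ce$ and $A(M)\subseteq B$.
\end{quotation}

Indeed, apply Proposition \ref{transfer} a second time, to an admissible subgroup contained in $\ker\theta'$ and a suitable large prime number $l$, and pass to Brauer characters. We obtain $\theta\in\Irr(F)$ that has the same stabilizer in $S$ as $\theta'$ and satisfies $(n-1)\theta(1)\le(n'-1)e$ [cf.\ Proposition \ref{basic}, (iii)]. By our choice of $N$, the constituents of $\theta|_N$ form an orbit $Fu$ of linear characters. Then $[F:E]\le\theta(1)\le ce$, and $M=N\cap\ker\theta$. Since $B$ is the stabilizer of $\theta$ in $A(N)$, Claim \ref*{reconstruct}.A follows.

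We apply Lemma \ref{subspace} to $(N,u,B)$, and also to $K'$, $u'$, and the inverse image of $\Phi(B)$ in $A'(K')$. This yields homomorphisms
\begin{equation*}
\eta:B\to N_F(E)/E;\qquad\eta':B\to\Gamma'.
\end{equation*}
Here $\eta'$ is surjective. In fact, for $\gamma\in\Gamma'$, the assignment $u'\mapsto\gamma u'$ extends to an automorphism of the semisimple $\Gamma'$-module $\Hom(K',\mu_p)$. Every such automorphism is induced by an element of $A'(K_1')$, by Lemma \ref{image}, (i), together with the identifications $H^1(F',V')=\Hom_{\Gamma'}(K'^{\ab},V')$ for all simple $\Fp[\Gamma']$-modules $V'$.

Let $V'\in\mathcal{V}(K',p)$; $V$ its image under the map of Proposition \ref{transfer}. Write $M'\defeq\ker\theta'$;
\begin{equation*}
W\defeq H^1(F/M,V)\subseteq H\defeq H^1(F,V);\qquad W'\defeq H^1(F'/M',V')\subseteq H'\defeq H^1(F',V').
\end{equation*}
By Lemma \ref{subspace}, (iii), $W'\cong V'$, where $B$ acts via $\eta'$; in particular, $W'$ is a simple $B$-module. Since $A(M)\subseteq B$, the image of $B$ in $\GL(H)$ contains $\GL(H;W)$ [cf.\ Lemma \ref{image}, (i)]. Similarly, the image of $B$ in $\GL(H')$ contains $\GL(H';W')$. For $\Phi(B)$ contains the image of $A'(K_1'\cap M')$, and $H^1(F'/(K_1'\cap M'),V')=W'$ because $[M':K_1'\cap M']$ is prime to $p$.

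\begin{quotation}
Claim \ref*{reconstruct}.B: It holds that $\dim W=\dim V'$. An element of $B$ acts on $W$ as a scalar if and only if it acts on $W'$ as a scalar.
\end{quotation}

Indeed, by Proposition \ref{transfer}, there exists an isomorphism $\PGL(H')\overset{\sim}{\to}\PGL(H)$ that is compatible with the homomorphisms from $B$. By Theorem \ref{finite}, (v), it is induced by a linear isomorphism of $H$ with $H'$ or with the dual of $H'$.

Suppose first that $n'=2$. Then $W'=H'$, so the image of $B$ in $\PGL(H)$ has order prime to $p$. If $W\neq H$, then $\GL(H;W)$ would contain a transvection, as $\dim H\ge 2$. Hence $W=H$, and the claim holds.

Suppose next that $n'\ge 3$. Then $\dim H'/W'\ge 2$, so the image of $B$ in $\PGL(H'/W')$ has order divisible by $p$. Moreover, $W'$ is the only nonzero proper $B$-stable subspace of $H'$. Thus, $H$ has exactly one nonzero proper $B$-stable subspace, and, as a projective representation of $B$, this subspace is either $W'$ or the dual of $H'/W'$. We have $W\neq 0$, since otherwise $B$ would surject onto $\GL(H)$. Since $B$ acts on $W$ through a group of order prime to $p$, the space $W$ is neither $H$ nor the dual of $H'/W'$. Hence $W$ is projectively equivalent to $W'$. Claim \ref*{reconstruct}.B follows.

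An element $g\in\ker\eta$ acts trivially on each $W$. By Claim \ref*{reconstruct}.B, $\eta'(g)$ then acts as a scalar on each simple $\Fp[\Gamma']$-module, and so is trivial, as $\Gamma'$ is center-free. Write $D\subseteq N_F(E)$ for the inverse image of $\eta(B)$. We obtain a surjection $\pi:D\twoheadrightarrow D/E\twoheadrightarrow\Gamma'$ that carries $\eta$ to $\eta'$. By Lemma \ref{subspace}, (ii), and Claim \ref*{reconstruct}.B, each $V$ contains a $D$-submodule $U_V\subseteq V^E$ such that
\begin{equation}\label{UV}
\dim U_V=\dim V';\qquad Z(U_V)=\pi^{-1}(Z(V')).
\end{equation}
In particular, $V$ is nontrivial, so $\dim V=c\dim V'$ by Proposition \ref{basic}, (iii). Since the simple module $V$ is a quotient of $\Ind_D^FU_V$, it holds that $[F:D]\ge c$. On the other hand,
\begin{equation*}
ce\ge[F:E]=[F:D][D:E]\ge[F:D]\,e.
\end{equation*}
We conclude that $[F:D]=c$, that $E=\ker\pi$, and that $V\cong\Ind_D^FU_V$.

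Thus, $U_V$ is a simple $\Fp[\Gamma']$-module of dimension $\ge 2$, which determines $V$, hence also $V'$. The map $V'\mapsto U_V$ is therefore a permutation of the finite set $\mathcal{V}(K',p)$, and every member of this set induces an absolutely simple $F$-module. Passing to Brauer characters, we obtain (a). If $c=1$, then $U_V=V$, and (b) follows from \eqref{UV} and the $S$-equivariance of $V'\mapsto V$. Proposition \ref{reconstruct} is thereby proved.
\end{proof}

\begin{thm}\label{outthm}
There exists an isomorphism $\alpha:F\overset{\sim}{\to}F'$, unique up to composition with an inner automorphism, such that $\Phi(g)$ is the class of $\alpha g\alpha^{-1}$ for all $g\in S$.
\end{thm}

\begin{proof}
For each admissible $K'$, the pairs $(D,\pi)$ as in Proposition \ref{reconstruct} form a nonempty finite set. As $K'$ varies, these sets form an inverse system, whose limit is nonempty. In view of Remark \ref{admrem}, (i), an element of the limit gives an open subgroup $D\subseteq F$ of index $c$ and a surjection $\alpha:D\twoheadrightarrow F'$ that satisfy (a), (b) for all nonlinear $\tau\in\Irr(F')$. The group $D$ is free pro-$\cC$ of rank $1+c(n-1)=n'$, so $\alpha$ is an isomorphism [cf.\ Proposition \ref{basic}, (i)]. Thus, by (a), every nonlinear irreducible character of $D$ induces an irreducible character of $F$.

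Take $l\in\Sigma(\cC)$ such that $l>c$; a surjection from $F$ onto a nonabelian group of order $l^3$; a nonlinear irreducible character $\chi$ of this quotient. Since $D$ also surjects onto this quotient, $\chi|_D$ is irreducible. The character $\Ind_D^F(\chi|_D)$ is then irreducible and contains $\chi$, which forces $c=1$ and $D=F$.

Now (b) says that $\alpha g\alpha^{-1}$ and $\Phi(g)$ have the same effect on $Z(\tau)$ for each nonlinear $\tau\in\Irr(F')$. By Lemma \ref{scalars}, they coincide in $\Out(F')$.

Finally, let $\alpha_1$ be another isomorphism with the stated property; $\beta\defeq\alpha^{-1}\alpha_1$. Then $a(g)\defeq\beta g\beta^{-1}g^{-1}$ lies in $F$ for all $g\in S$. By Proposition \ref{centralizer}, $\beta$ is inner.
\end{proof}

\begin{cor}\label{maincor}
Let $\cC$ be a large full-formation; $F$, $F'$ free pro-$\cC$ groups of finite rank $\ge 2$. Then the following hold:
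\begin{enumerate}
\item Every open homomorphism from an open subgroup of $\Out(F)$ to $\Out(F')$ is induced by a unique outer isomorphism $F\overset{\sim}{\to}F'$.
\item Every open homomorphism $\Psi$ from an open subgroup $S\subseteq\Aut(F)$ to $\Aut(F')$ is induced by a unique isomorphism $F\overset{\sim}{\to}F'$.
\end{enumerate}
\end{cor}

\begin{proof}
Assertion (i) is obtained by applying Theorem \ref{outthm} to the inverse image in $\Aut(F)$ of the given open subgroup.

For assertion (ii), apply Theorem \ref{outthm} to the composite $S\to\Aut(F')\to\Out(F')$. We may then assume that $F=F'$, and that $\Psi(g)=a(g)g$ for a continuous map $a:S\to F$. The inverse image of $F$ via $\Psi$ is $U\defeq S\cap F$, so $\Psi$ restricts to an open homomorphism $\beta:U\to F$ with $\ker\beta=\ker\Psi$. Since $\beta(g(x))=\Psi(g)(\beta(x))$, Proposition \ref{centralizer} applies and shows that $\beta$ is injective. Hence $\Psi$ is an isomorphism onto an open subgroup, and we conclude by Theorem \ref{autthm}.
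\end{proof}

\begin{rem}\label{lastrem}
\mbox{}
\begin{enumerate}
\item It is essential in Corollary \ref{maincor} that the same $\cC$ is used for $F$ and $F'$. If $F$ is free profinite, and $F'$ is its maximal prosolvable quotient, then the natural homomorphism $\Out(F)\to\Out(F')$ is surjective by Lemma \ref{lift}, although $F\not\cong F'$.
\item The arguments of \S 3 and \S 4 require arbitrarily large prime numbers in $\Sigma(\cC)$. We therefore leave the following open:
\begin{quotation}
\noindent Question: Is $\Out(F)$ complete when $F$ is a free pro-$p$ group of finite rank $\ge 2$?
\end{quotation}
\end{enumerate}
\end{rem}

\begin{thebibliography}{BELRVW}

\bibitem[Ar]{Ar} E. Artin, \textit{The orders of the linear groups}, Comm. Pure Appl. Math. \textbf{8} (1955), 355--365.

\bibitem[At]{At} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, and R. A. Wilson, \textit{Atlas of finite groups}, Oxford University Press, 1985.

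\bibitem[BELRVW]{Bet} Y. Barnea, M. Ershov, A. Le Boudec, C. D. Reid, M. Vannacci, and T. Weigel, \textit{On commensurators of free groups and free pro-$p$ groups}, arXiv:2507.04120.

\bibitem[BEW]{BEW} Y. Barnea, M. Ershov, and T. Weigel, \textit{Abstract commensurators of profinite groups}, Trans. Amer. Math. Soc. \textbf{363} (2011), 5381--5417.

\bibitem[BV]{BV} M. R. Bridson and K. Vogtmann, \textit{Automorphisms of automorphism groups of free groups}, J. Algebra \textbf{229} (2000), 785--792.

\bibitem[BW]{BW} M. R. Bridson and R. D. Wade, \textit{Commensurations of $\Aut(F_N)$ and its Torelli subgroup}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[CSLMS]{Cet} G. Cornelissen, B. de Smit, X. Li, M. Marcolli, and H. Smit, \textit{Characterization of global fields by Dirichlet $L$-series}, Res. Number Theory \textbf{5} (2019).

\bibitem[DL]{DL} F. Dalla Volta and A. Lucchini, \textit{Finite groups that need more generators than any proper quotient}, J. Austral. Math. Soc. Ser. A \textbf{64} (1998), 82--91.

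\bibitem[D]{D} J. Dieudonn\'e, \textit{La g\'eom\'etrie des groupes classiques}, 3rd ed., Springer, 1971.

\bibitem[DDMS]{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann, and D. Segal, \textit{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem[DF]{DF} J. L. Dyer and E. Formanek, \textit{The automorphism group of a free group is complete}, J. London Math. Soc. (2) \textbf{11} (1975), 181--190.

\bibitem[FH]{FH} B. Farb and M. Handel, \textit{Commensurations of $\Out(F_n)$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{105} (2007), 1--48.

\bibitem[G]{G} W. Gasch\"utz, \textit{\"Uber modulare Darstellungen endlicher Gruppen, die von freien Gruppen induziert werden}, Math. Z. \textbf{60} (1954), 274--286.

\bibitem[GL]{GL} F. Grunewald and A. Lubotzky, \textit{Linear representations of the automorphism group of a free group}, Geom. Funct. Anal. \textbf{18} (2009), 1564--1608.

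\bibitem[GH]{GH} R. M. Guralnick and C. Hoffman, \textit{The first cohomology group and generation of simple groups}, in: Groups and geometries (Siena, 1996), Birkh\"auser, 1998, 81--89.

\bibitem[HW]{HW} C. Horbez and R. D. Wade, \textit{Commensurations of subgroups of $\Out(F_N)$}, Trans. Amer. Math. Soc. \textbf{373} (2020), 2699--2742.

\bibitem[J]{J} M. Jarden, \textit{Normal automorphisms of free profinite groups}, J. Algebra \textbf{62} (1980), 118--123.

\bibitem[JR]{JR} M. Jarden and J. Ritter, \textit{Normal automorphisms of absolute Galois groups of $\mathfrak{p}$-adic fields}, Duke Math. J. \textbf{47} (1980), 47--56.

\bibitem[K]{K} D. G. Khramtsov, \textit{Completeness of groups of outer automorphisms of free groups} (Russian), in: Group-theoretic investigations, Akad. Nauk SSSR Ural. Otdel., Sverdlovsk, 1990, 128--143.

\bibitem[LP]{LP} M. J. Larsen and R. Pink, \textit{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011), 1105--1158.

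\bibitem[LM]{LM} A. Lucchini and F. Morini, \textit{On the probability of generating finite groups with a unique minimal normal subgroup}, Pacific J. Math. \textbf{203} (2002), 429--440.

\bibitem[MN]{MN} A. Minamide and H. Nakamura, \textit{The automorphism groups of the profinite braid groups}, Amer. J. Math. \textbf{144} (2022), 1159--1176.

\bibitem[MST]{MST} A. Minamide, K. Sawada, and S. Tsujimura, \textit{Families preserving isomorphisms via techniques in anabelian geometry: with an application to a generalized Neukirch-Uchida theorem}, arXiv:2608.01417.

\bibitem[RZ]{RZ} L. Ribes and P. Zalesskii, \textit{Profinite groups}, 2nd ed., Springer, 2010.

\bibitem[So]{So} P. Solomatin, \textit{A note on representations of finite groups with a view towards the Neukirch-Uchida theorem}, arXiv:2611.39872.

\bibitem[T]{T} V. A. Tolstykh, \textit{On the outer automorphism groups of free groups}, arXiv:2505.12922.

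\bibitem[U]{U} K. Uchida, \textit{Isomorphisms of Galois groups}, J. Math. Soc. Japan \textbf{28} (1976), 617--620.

\end{thebibliography}

\end{document}
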